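# Global weak solutions of the full Ericksen–Leslie system in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the three-dimensional Ericksen–Leslie system without director inertia, for all finite-energy data, all positive Frank constants and the full Leslie stress. The director has unit length, the elastic force is written through the molecular field, and the equations contain no defect measure. The solutions satisfy the energy inequality and weak–strong uniqueness. The proof rests on a small-energy regularity theorem for the Oseen–Frank energy that needs no monotonicity formula, and on divergence-free test functions that avoid the moving concentration set of the director.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain. Write $(\nabla f)_{ij}=\partial_jf_i$ and $\Pi_z=I-z\otimes z$. Let $G^s,G^a$ be the symmetric and antisymmetric parts of a matrix $G$. The Ericksen–Leslie system for the velocity $u$ and director $d$ of a nematic liquid crystal is

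$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\operatorname{div}\sigma^L-(\nabla d)^Th,&&\operatorname{div}u=0,\\
&h+\lambda_1\mathring d+\lambda_2\Pi_dAd=0,&&|d|=1,
\end{aligned}\tag{1.1}
$$

with $(u,d)=(u_0,d_0)$ at $t=0$ and $(u,d)=(0,d_0)$ on $\partial\Omega$. Here $A=(\nabla u)^s$, $\mathring d=\partial_td+u\cdot\nabla d-(\nabla u)^ad$, and

$$
\sigma^L=\alpha_1(d\cdot Ad)\,d\otimes d+\alpha_2\mathring d\otimes d+\alpha_3d\otimes\mathring d+\alpha_4A+\alpha_5Ad\otimes d+\alpha_6d\otimes Ad .
$$

As in Jiang–Luo [JL], we assume $\lambda_1=\alpha_2-\alpha_3$, $\lambda_2=\alpha_5-\alpha_6=-(\alpha_2+\alpha_3)$, and

$$
\alpha_1\ge0,\qquad\alpha_4>0,\qquad\lambda_1<0,\qquad\alpha_5+\alpha_6+\lambda_2^2/\lambda_1\ge0 .\tag{1.2}
$$

The molecular field $h$ is minus the gradient, among unit vector fields, of the Oseen–Frank energy $E(d)=\int_\Omega W(d,\nabla d)$. Let $K_1,K_2,K_3>0$ and $K_0=\min K_i$. Up to a null Lagrangian, which changes $E$ by a constant,

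$$
2W=K_0|\nabla d|^2+(K_1-K_0)(\operatorname{div}d)^2+(K_2-K_0)(d\cdot\operatorname{curl}d)^2+(K_3-K_0)|d\times\operatorname{curl}d|^2 .
$$

The Ericksen stress is $T(z,P)=W(z,P)I-P^TW_P(z,P)$. For $d\in H^2_{\rm loc}$,

$$
\operatorname{div}T(d,\nabla d)=-(\nabla d)^Th .\tag{1.3}
$$

We call the left side the *stress form* of the elastic force, and the right side its *molecular-field form*.

### 1.2 Previous results

Jiang and Luo [JL] treat the system with an inertial term $\rho_1\ddot d$. They construct classical solutions for short time or small data, and ask for global weak solutions under the constraint $|d|=1$. In three dimensions this has been open even for $\rho_1=0$, which is (1.1). The best results known to us are the following.

- In two dimensions, global weak solutions exist for all finite-energy data; see [LLW], [WW] and [Ko].
- In three dimensions, Lin and Wang [LW1] treat the simplified system, which has equal Frank constants and no Leslie coupling. They assume that $d_0$ takes values in a hemisphere. This hypothesis is still made in recent work [BN]. Kortum and Wang [KW] treat the simplified system for axisymmetric data without swirl.
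- For (1.1) in three dimensions, Lasarzik constructed measure-valued, dissipative and energy-variational solutions [La1, La3, La4], and proved weak–strong uniqueness [La2]. In these notions the equations contain defect measures or are replaced by inequalities.

### 1.3 Results

We use only the following structure, with all coefficients smooth in $z\in S^2$.

- $W(z,P)=\frac12\mathbb A(z)P:P$, where $\mathbb A(z)$ is symmetric and positive definite on $\mathbb R^{3\times3}$. We extend $\mathbb A$ smoothly to $z\in\mathbb R^3$.
- $\gamma>0$, and $L_z:\mathbb R^{3\times3}\to z^\perp$ is linear.
- $q_z$ is a symmetric bilinear form on trace-free matrices, with $q_z(G,G)\ge c|G^s|^2$.

For (1.1), take $\gamma=-\lambda_1$, $L_zG=G^az+\gamma^{-1}\lambda_2\Pi_zG^sz$, and

$$
q_z(G,G)=\alpha_4|G^s|^2+(\alpha_1+\lambda_2^2/\gamma)(z\cdot G^sz)^2+(\alpha_5+\alpha_6-\lambda_2^2/\gamma)|G^sz|^2 .
$$

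The director equation then gives $\sigma^L:G=q_d(\nabla u,G)-h\cdot L_dG$. The simplified system is the case $W=\frac12|P|^2$, $L=0$, $q(G,G)=|G|^2$, $\gamma=1$.

Let $\mathsf H,\mathsf V,\mathsf X$ be the closures of the divergence-free fields in $C_c^\infty(\Omega)$ in $L^2$, $H^1$ and $W^{1,4}$. Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and product of $L^2(\Omega)$. Put

$$
\begin{gathered}
\mathcal A=\{d\in H^1(\Omega;S^2):d-d_0\in H^1_0\},\\
Q_d(u,\phi)=\int_\Omega q_d(\nabla u,\nabla\phi),\qquad\mathcal B_du=(\nabla d)u-L_d\nabla u .
\end{gathered}
$$

By Korn's inequality, $Q_d$ is coercive on $\mathsf V$. The molecular field of an $S^2$-valued $H^1$ map is the distribution

$$
\langle h[d],\varphi\rangle=-\int W_P(d,\nabla d):\nabla(\Pi_d\varphi)+W_z(d,\nabla d)\cdot\Pi_d\varphi .\tag{1.4}
$$

For the Dirichlet energy, $h[d]=\Delta d+|\nabla d|^2d$.

**Definition.** A *weak solution* is a pair $u\in C_w([0,\infty);\mathsf H)\cap L^2(0,\infty;\mathsf V)$, $d\in C_w([0,\infty);H^1)$, with $d(t)\in\mathcal A$ and initial value $(u_0,d_0)$, such that $h=h[d]\in L^2(\Omega\times(0,\infty))$ and

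$$
\tfrac{d}{dt}(u,\phi)-(u\otimes u,\nabla\phi)+Q_d(u,\phi)+(h,\mathcal B_d\phi)=0\quad\text{in }\mathcal D'(0,\infty),\ \text{for all }\phi\in\mathsf X,\tag{1.5}
$$

$$
\partial_td+\mathcal B_du=h/\gamma,\tag{1.6}
$$

$$
\tfrac12\|u(t)\|^2+E(d(t))+\int_0^t\big(Q_d(u,u)+\gamma^{-1}\|h\|^2\big)\le\mathcal E_0:=\tfrac12\|u_0\|^2+E(d_0)\quad\text{for all }t.\tag{1.7}
$$

**Theorem 1.** *For every $u_0\in\mathsf H$ and $d_0\in H^1(\Omega;S^2)$ there is a global weak solution with the following further properties.*

*(a) For a.e. $t$ there is a relatively closed set $\Sigma_t\subset\Omega$ with $\mathcal H^1(\Sigma_t)\le C\mathcal E_0$ such that $d(t)\in H^2_{\rm loc}(\Omega\setminus\Sigma_t)$. In particular, (1.3) holds outside $\Sigma_t$.*

*(b) If (1.7) is an equality for a.e. $t<t_1$, then (1.3) holds in $\mathcal D'(\Omega\times(0,t_1))$.*

**Theorem 2.** *If there is a solution that is smooth on $\overline\Omega\times[0,t_1]$, then every weak solution with the same data coincides with it on $[0,t_1]$.*

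The main elliptic ingredient is the following estimate. Admissible maps are defined in Section 2 and include all $H^2$ maps.

**Theorem 3.** *There are $\varepsilon_*>0$ and $C$, depending only on $W$, with the following property. If $d:B_{4r}\to S^2$ is admissible, $h=h[d]$, and*

$$
\frac1r\int_{B_{4r}}|\nabla d|^2+r\int_{B_{4r}}|h|^2\le\varepsilon_*,
$$

*then*

$$
\int_{B_r}|\nabla^2d|^2+|\nabla d|^4\le C\int_{B_{4r}}r^{-2}|\nabla d|^2+|h|^2 .
$$

Small-energy regularity was known for Oseen–Frank minimizers [HKL1]. For stationary points of the Dirichlet energy it rests on the monotonicity formula [Ev, Be], and no such formula is known for general Frank constants [LW2]. To our knowledge, Theorem 3 is new even for smooth maps with $h=0$.

**Scope.** Theorem 1 uses the molecular-field form of the force, as [EL] does for penalized models. The force is then the product of the two $L^2$ functions $\nabla d$ and $h[d]$. The result is new even for the simplified system.

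For their restricted data, [LW1] and [KW] obtain the stress form. We do not prove (1.3) across $\Sigma_t$ in general, so existence in the stress form for arbitrary data remains open. That identity is not stable under weak limits, even for harmonic maps [DLL]. We also do not treat $\rho_1>0$.

**Idea of the proof.** Theorem 3 confines the concentration of approximate solutions to sets of finite length. Such sets have zero $H^1$ capacity, so a flow with finite viscous dissipation should not be able to balance a force carried by them. Section 4 proves this for moving sets and divergence-free test functions. The conclusion is a concentration-cancellation phenomenon in the sense of DiPerna and Majda, as in [Ko, KW], but here it is caused by viscosity.

## 2. Small-energy regularity

Since $\Pi_d\nabla d=\nabla d$, formula (1.4) can be written

$$
h[d]=\operatorname{div}\big(\tilde{\mathbb A}(d)\nabla d\big)+b(d,\nabla d).\tag{2.1}
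$$

Here $\tilde{\mathbb A}(z)P=\Pi_z\mathbb A(z)(\Pi_zP)+(I-\Pi_z)P$ is positive definite, and $b(z,P)$ is smooth in $z$ and quadratic in $P$. Since the dimension is three,

$$
\operatorname{tr}T=W,\qquad|T|\le CW.\tag{2.2}
$$

We call $d\in H^1(U;S^2)$ *admissible* if $h[d]\in L^2(U)$, identity (1.3) holds in $\mathcal D'(U)$, and for some $\Gamma<\infty$ and all balls $B_r\subset U$,

$$
\int_{B_{r/2}}|\nabla d|^2\le C_*r^{-2}\int_{B_r}|d-d_{B_r}|^2+\Gamma r^2 .\tag{2.3}
$$

Here $d_{B_r}$ is the mean, and $C_*=C_*(W)$ is a large constant fixed by the next lemma. By interpolation, all $H^2$ maps are admissible. No estimate below depends on $\Gamma$. Condition (2.3) serves only to guarantee that certain smallest scales are positive.

**Lemma 2.1.** *Let $a>0$ and $f\in L^2(\Omega;\mathbb R^3)$. Every minimizer $e\in\mathcal A$ of $E(e)+\frac a2\|e-f\|^2$ is admissible, with $h[e]=a\Pi_e(e-f)$.*

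*Proof.* The variations $(e+t\varphi)/|e+t\varphi|$ and $e\circ(\mathrm{id}+t\varphi)$ give the formula for $h[e]$ and (1.3).

Since $|e|=1$, the map $e$ also minimizes $E-a(f,\cdot)$. We use the extension lemma of [HKL2, Appendix]: if $v\in H^1(B_R;\mathbb R^3)$ and $|v|=1$ on $\partial B_R$, then some $w\in H^1(B_R;S^2)$ has the same trace and satisfies $\int|\nabla w|^2\le C\int|\nabla v|^2$, with $C$ absolute.

For $\rho<R\le r$, apply this to $v=e-\zeta(e-e_{B_r})$, where $\zeta$ is a cutoff between $B_\rho$ and $B_R$. Minimality, together with Poincaré's inequality for $e-w$, gives

$$
\int_{B_\rho}|\nabla e|^2\le C\int_{B_R\setminus B_\rho}|\nabla e|^2+\frac C{(R-\rho)^2}\int_{B_r}|e-e_{B_r}|^2+Ca^2r^2\|f\|^2 .
$$

Hole filling and the standard iteration lemma give (2.3). ∎

**Lemma 2.2.** *For each $\beta>0$ there is $\varepsilon>0$ with the following property. Suppose that $d\in H^1(B_3;S^2)$, $h=h[d]\in L^2(B_3)$, and $\int_{B_\rho(x)}|\nabla d|^2\le\varepsilon\rho^{1+\beta}$ for $x\in B_2$ and $\rho\le1$. Then*

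$$
\int_{B_1}|\nabla^2d|^2+|\nabla d|^4\le C\int_{B_3}|\nabla d|^2+|h|^2 .
$$

*Proof.* The Newtonian potential $\Psi$ of $|\nabla d|^21_{B_2}$ is at most $C_\beta\varepsilon$. Testing its equation with $f^2/\Psi$ gives

$$
\int_{B_2}|\nabla d|^2f^2\le C_\beta\varepsilon\int|\nabla f|^2\qquad\text{for }f\in H^1_0(B_2).
$$

Let $w=D_sd$ be a difference quotient with small step $s$, and let $d^s$ be the corresponding translate of $d$. Let $\zeta\in C_c^\infty(B_{3/2})$ equal $1$ on $B_1$. Testing (2.1) with $D_{-s}(\zeta^2w)$ gives

$$
\int|\nabla(\zeta w)|^2\le C\int(|\nabla d|^2+|\nabla d^s|^2)|\zeta w|^2+C\int_{B_3}|\nabla d|^2+|h|^2 .
$$

By the previous inequality, the first term on the right is at most $CC_\beta\varepsilon$ times the left side. For small $\varepsilon$, both are therefore bounded by a multiple of the last term. Let $s\to0$. ∎

**Proposition 2.3.** *There are $\vartheta\in(0,\frac18)$ and $\varepsilon_0>0$, depending only on $W$, with the following property. Let $d$ be admissible in $U$, let $\Lambda>0$ satisfy $\Lambda\ge\|h[d]\|_{L^2(U)}$, and put*

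$$
\Theta(x,r)=\frac1r\int_{B_r(x)}W(d,\nabla d)+r^{1/2}\Lambda .
$$

*If $B_r(x)\subset U$ and $\Theta(x,r)\le\varepsilon_0$, then $\Theta(x,\vartheta r)\le\frac12\Theta(x,r)$.*

Theorem 3 follows at once. Scale to $r=1$, take $\Lambda=\varepsilon_*^{1/2}$, iterate the decay at each point of $B_2$, and apply Lemma 2.2.

*Proof.* We analyze defect measures in the manner of Lin [Li]. Two choices of a smallest scale replace monotonicity. Under $d\mapsto d(x_0+\lambda\,\cdot)$ we multiply $\Lambda$ by $\lambda^{1/2}$ and $\Gamma$ by $\lambda$. This preserves admissibility and $\Theta$.

**Step 1. Linearization.** Let $d_k$ be admissible on a ball $U$, or on congruent cylinders converging to a cylinder $U$. Suppose that $\Lambda_k\le\varepsilon_k\to0$ and that the measures

$$
\mu_k=\varepsilon_k^{-1}W(d_k,\nabla d_k)\,dx
$$

have bounded mass. Put $v_k=\varepsilon_k^{-1/2}(d_k-\bar d_k)$, where $\bar d_k$ is the mean. Along a subsequence, $\mu_k\rightharpoonup\mu$ in $U$, $d_k$ tends a.e. to a constant $z\in S^2$, and $v_k\rightharpoonup v$ in $H^1_{\rm loc}$.

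By (2.1), $\operatorname{div}(\tilde{\mathbb A}(z)\nabla v)=0$. Also $z^T\nabla v=0$. Hence $v$ is smooth, $\operatorname{div}T(z,\nabla v)=0$, and

$$
\sup_{U'}|\nabla v|^2\le C(U',U)\,\mu(U)\qquad\text{for }U'\Subset U.\tag{2.4}
$$

Let $\nu$ and $M$ be the limits, as measures, of $W(d_k,\nabla v_k-\nabla v)$ and $T(d_k,\nabla v_k-\nabla v)$. The cross terms tend weakly to zero, and $\varepsilon_k^{-1}(\nabla d_k)^Th[d_k]\to0$ in $L^1$. Thus (1.3) and (2.2) give

$$
\mu=W(z,\nabla v)\,dx+\nu,\qquad\operatorname{div}M=0,\qquad\operatorname{tr}M=\nu,\qquad|M|\le C\nu .\tag{2.5}
$$

Write $\Sigma=\operatorname{supp}\nu\subset U$. If $\nu=0$, then

$$
\mu(B_\rho(x))\le C\rho^3\sup_{B_{2\rho}(x)}|\nabla v|^2\qquad\text{whenever }\overline B_{2\rho}(x)\subset U.\tag{2.6}
$$

By (2.3), the same estimate holds if $\Gamma_k/\varepsilon_k\to0$.

**Step 2. A smallest counterexample.** Fix $\vartheta$ so small that (2.4) and (2.6), with $U=B_1$ and $\mu(B_1)\le1$, imply $\vartheta^{-1}\mu(\overline B_\vartheta)+\vartheta^{1/2}<\frac12$.

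Suppose that the proposition fails for each $\varepsilon_0=1/k$, with map $d_k$ and constant $\Lambda_k$. Call a ball *bad* if it violates the assertion for this $k$. Rescale one bad ball for each $k$ to $B_1$, and put $\varepsilon_k=\Theta_k(0,1)$. Step 1 applies, and by the choice of $\vartheta$ the limit cannot satisfy (2.6).

If the chosen ball had radius $r$, then the rescaled value of $\Gamma_k/\varepsilon_k$ is at most the original value of $r^{1/2}\Gamma_k/\Lambda_k$. If arbitrarily small bad balls existed for infinitely many $k$, we could make this tend to zero and obtain (2.6). So for large $k$ the radii of bad balls have a positive infimum.

Choose a bad ball with radius less than twice this infimum. After rescaling, *no ball of radius at most $\frac12$ in $B_1$ is bad*, and $\nu\neq0$.

Steps 3 and 4 apply to this limit. They also apply to any limit as in Step 1 obtained by magnifying subregions of $B_1$ while keeping the same $\varepsilon_k$.

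**Step 3. Lower density.** We claim that

$$
\mu(\overline B_\rho(x))\ge\rho/2\qquad\text{for }x\in\Sigma,\quad\rho\le\tfrac14,\quad\overline B_\rho(x)\subset U.\tag{2.7}
$$

Otherwise there is $\rho'<\rho$ such that $\Theta_k(y,\rho')\le\varepsilon_k$ for all $y$ near $x$ and all large $k$. No ball of this or smaller radius is bad. Iteration gives $\Theta_k(y,s)\le C\varepsilon_k(s/\rho')^\beta$ for $s\le\rho'$, where $\vartheta^\beta=\frac12$. By Lemma 2.2, $v_k$ is bounded in $H^2$ near $x$. Then $\nu=0$ near $x$, a contradiction.

Let $\theta^*(x)=\limsup_{\rho\to0}\nu(B_\rho(x))/(2\rho)$. Recall that $\theta^*\ge t$ on a Borel set $S$ implies $\nu(S)\ge t\mathcal H^1(S)$ [AFP, Theorem 2.56]. Hence $\mathcal H^1|_\Sigma\le4\nu$, and $\theta^*<\infty$ holds $\mathcal H^1$-a.e.

Moreover, $\Sigma\ne\emptyset$ implies $\mathcal H^1(\Sigma)>0$. Otherwise some small sphere about a point $x\in\Sigma$ misses $\Sigma$. Testing $\operatorname{div}M=0$ with $y-x$, cut off near that sphere, shows that $\nu$ vanishes inside it.

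**Step 4. Tangent lines.** Let $x\in\Sigma$ be a Lebesgue point of $dM/d\nu$, with value $M_0$, and suppose $\theta^*(x)<\infty$. These conditions hold $\mathcal H^1$-a.e. on $\Sigma$.

Along a sequence $\rho\to0$, the measures $\rho^{-1}\mu(x+\rho\,\cdot)$ converge to a measure $\nu_\infty$, to which the smooth part of $\mu$ contributes nothing. By (2.5), $\operatorname{div}(M_0\nu_\infty)=0$ and $\operatorname{tr}M_0=1$. Therefore $\nu_\infty$ is invariant under translations along a nonzero row of $M_0$. It is the product of length in this direction and a measure on the orthogonal plane.

By (2.7), $\nu_\infty(\overline B_s(y))\ge s/2$ for all $s>0$, both at $y=0$ and at every $y\in\operatorname{supp}\nu_\infty$. So every point in the support of the planar measure is an atom of mass at least $\frac14$. Near the origin, therefore,

$$
\nu_\infty=m'\,\mathcal H^1|_{\mathbb Re}\qquad\text{for some }e\in S^2\text{ and }\tfrac14\le m'\le\theta^*(x).\tag{2.8}
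$$

**Step 5. Cells.** The limit of Step 2 has a tangent line (2.8). Fix $m\ge1$ larger than its multiplicity. Then fix a small $\eta>0$, depending only on $m$ and $W$.

Let $Z(x,e,r)=\{y:|(y-x)\cdot e|<r,\ |\Pi_e(y-x)|<r\}$. Call such a cylinder $Z\subset B_1$ a *$k$-cell* of radius $r$ if

$$
\begin{gathered}
\mu_k(Z)\le2mr,\qquad\mu_k\big(Z\cap\{|\Pi_e(y-x)|>\eta r\}\big)\le\eta r,\\
\mu_k\big(Z\cap\{|(y-x)\cdot e|<r/2\}\big)\ge r/8 .
\end{gathered}\tag{2.9}
$$

A tangent line with $m'<m$ satisfies these inequalities strictly. It therefore yields arbitrarily small cylinders, each of which is a $k$-cell for all large $k$. In particular, $k$-cells exist for large $k$.

Take any sequence of $k$-cells and rescale them to $Z_k=Z(0,e_k,1)$. Apply Step 1, choosing coordinates $y=(y',y_3)$ in which the limit cylinder is $Z=\{|y'|<1,\ |y_3|<1\}$. By (2.9) and (2.4),

$$
\begin{gathered}
\mu(Z)\le2m,\qquad\mu(\{|y'|>\eta\})\le\eta,\\
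\nu(\{|y'|\le\eta,\ |y_3|\le\tfrac12\})\ge\tfrac18-\eta-Cm\eta^2\ge\tfrac1{16}.
\end{gathered}\tag{2.10}
$$

Thus $\Sigma\ne\emptyset$, and (2.7) rules out (2.6). As in Step 2, it follows that for large $k$ the radii of $k$-cells have a positive infimum.

Choose $k$-cells with radius less than twice this infimum. After rescaling, *$Z_k$ contains no cell of radius at most $\frac12$*. By Step 4, $\theta^*\ge m$ holds $\mathcal H^1$-a.e. on $\Sigma$. Hence

$$
\nu\ge m\,\mathcal H^1|_\Sigma,\qquad\mathcal H^1(\Sigma)\le2 .\tag{2.11}
$$

**Step 6. The smallest cell can be halved.** By (2.10) and (2.11), $\mathcal H^1(\Sigma\cap\{|y'|>\eta\})\le\eta$. So $\Sigma$ misses $\{|y'|=\rho\}$ for some $\rho\in(\frac14,\frac12)$. The restriction $M'$ of $M$ to $\{|y'|<\rho\}$ is then divergence-free in the slab $\{|y_3|<1\}$.

Testing with $(0,0,f(y_3))$ shows that there is a constant *flux* $\Phi$ such that $\int f(y_3)\,dM'_{33}=\Phi\int f$ for all $f\in C_c^\infty(-1,1)$. Fix such an $f$ with $0\le f\le1$ and $f=1$ on $[-\frac12,\frac12]$. Testing with $(f(y_3)y',0)$ gives

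$$
\Big|\int f\,d(M'_{11}+M'_{22})\Big|\le C\int|y'|\,d\nu\le Cm\eta .
$$

Since $\operatorname{tr}M=\nu$, we obtain $\Phi\int f\ge\frac1{16}-Cm\eta>0$.

For each $a\in(0,1)$, the compact set $\Sigma\cap\{|y'|<\rho,\ |y_3|\le a\}$ contains a continuum meeting both planes $y_3=\pm a$. Otherwise, by the cut-wire theorem [Na, Theorem 5.2], it is a disjoint union of two compact sets, each missing one of the planes. The restriction of $M'$ to either set is divergence-free in $\{|y_3|<a\}$. Its flux is constant and vanishes near one end. This contradicts $\Phi>0$.

Let $a\to1$ and take a Hausdorff limit $S$ of these continua. Length is lower semicontinuous on continua [Fa, Theorem 3.18], so $\mathcal H^1(S)\le2$. Since $S$ joins the planes $y_3=\pm1$, it is a vertical segment. Also $S\cap Z\subset\Sigma$. Now (2.10) and (2.11) force

$$
\mu=m\,\mathcal H^1|_S .
$$

Since $\mu_k(Z_k)\le2m=\mu(Z)$, the $\mu_k$-mass of $Z_k$ outside any neighborhood of $S$ tends to zero.

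Let $p_k\perp e_k$ converge to the midpoint of $S$. For large $k$, the cylinders $Z(p_k\pm\frac12e_k,e_k,\frac12)$ are disjoint subsets of $Z_k$, and both satisfy the last two conditions in (2.9). Their masses sum to at most $2m$, so one of them also satisfies the first. It is a cell of radius $\frac12$, which is a contradiction. ∎

## 3. Consequences for maps of bounded energy

Fix a compact set $K\subset\Omega$. In this section constants may depend on $K$ and on a bound for $E(d)$, except in the length estimate of Lemma 3.1.

For small $\rho$, consider the balls $B_\rho(a)$, $a\in\rho\mathbb Z^3$, that meet $K$. They cover $K$. Call such a ball *dense* for $d$ if $\int_{B_{4\rho}(a)}|\nabla d|^2>\varepsilon_*\rho/2$. Let $D_\rho(d)$ be the union of the dense balls. Then

$$
\#\{\text{dense balls}\}\le C/\rho,\qquad|D_\rho(d)|\le C\rho^2 .\tag{3.1}
$$

If $d$ is admissible and $\rho\|h[d]\|^2\le\varepsilon_*/2$, Theorem 3 gives

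$$
\sum_{B\text{ not dense}}\int_B|\nabla^2d|^2+|\nabla d|^4\le C\rho^{-2}.\tag{3.2}
$$

**Lemma 3.1.** *(i) Let $d_k$ be admissible in $\Omega$, with $E(d_k)$ and $\|h[d_k]\|$ bounded and $d_k\to d$ in $L^2$. Then $\nabla d_k\to\nabla d$ in measure and $h[d_k]\rightharpoonup h[d]$ in $L^2$. Moreover, $d\in H^2_{\rm loc}(\Omega\setminus\Sigma)$ for a relatively closed set $\Sigma$ with $\mathcal H^1(\Sigma)\le C(W)\limsup E(d_k)$.*

*(ii) Let $d_k(t)$ be admissible for $t$ in a bounded interval. Suppose that the energies are uniformly bounded, $h[d_k]$ is bounded in $L^2_{t,x}$, and $d_k(t)\to d(t)$ in $L^2$ for each $t$. Then $\nabla d_k\to\nabla d$ in space-time measure and $h[d_k]\rightharpoonup h[d]$ in $L^2_{t,x}$.*

*Proof.* (i) It suffices to argue along a subsequence on which $|\nabla d_k|^2dx\rightharpoonup\mu$ and $h[d_k]\rightharpoonup\bar h$. Let $\Sigma$ be the set of points having no neighborhood on which $d_k$ is eventually bounded in $H^2$. By Theorem 3, $\mu(\overline B_{4r}(x))\ge\varepsilon_*r/2$ for $x\in\Sigma$ and small $r$. This gives the length estimate.

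Outside $\Sigma$, the convergence is locally strong in $H^1$. This gives convergence in measure, and $h[d]=\bar h$ outside $\Sigma$.

Sets of finite length in $\mathbb R^3$ have zero $H^1$ capacity [EG, §4.7]. Given a test function $\varphi$, we may therefore choose cutoffs $0\le\chi_n\le1$ that equal $1$ near $\Sigma\cap\operatorname{supp}\varphi$ and tend to zero in $H^1$ and a.e. By (2.1), $h[d]-\bar h\in\operatorname{div}L^2+L^1$. Thus $\langle h[d]-\bar h,\varphi\rangle=\langle h[d]-\bar h,\chi_n\varphi\rangle\to0$.

(ii) For a space-time test function $\varphi$, put

$$
f_k(t)=|\langle h[d_k(t)]-h[d(t)],\varphi(t)\rangle|+\int_\Omega\min(1,|\nabla d_k-\nabla d|).
$$

These functions are uniformly bounded. By (i), $f_k(t)1_{\{\|h[d_k(t)]\|\le R\}}\to0$ for each $t$ and $R$. The excluded times have measure at most $C/R^2$. Hence $\int f_k\to0$. ∎

The next lemma replaces the upper density bound that monotonicity would provide.

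**Lemma 3.2.** *There is $\theta=\theta(W)>0$ with the following property. Let $d$ be admissible in $\Omega$. Let $S$ be a finite union of balls that meet $K$ and whose radii have sum $\rho\le R:=\frac13\operatorname{dist}(K,\partial\Omega)$. Then*

$$
\int_S|\nabla d|^2\le C\rho^\theta\big(1+\|h[d]\|^2\big).
$$

*Proof.* Test (1.3) with $y-x$ on $B_r(x)$ and use (2.2). For a.e. $r$,

$$
\int_{B_r}W\le Cr\int_{\partial B_r}W+r\int_{B_r}|h||\nabla d| .
$$

Apply the ball construction of Jerrard and Sandier [SS, Chapter 4]. Whenever two closed balls meet, replace them by one ball that contains both and whose radius is the sum of theirs. Otherwise, dilate each ball about its center at the rate $r'=r$. At time $s$ the radii have sum $\rho e^s$, and the balls stay in $\Omega$ while $\rho e^s\le R$.

Let $\mathcal W(s)$ be the integral of $W$ over their union. It can only jump upward at the finitely many mergers. Between mergers, summing the inequality above and using Young's inequality gives

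$$
\theta\,\mathcal W\le\mathcal W'+\rho^2e^{2s}\|h\|^2
$$

for some $\theta\in(0,1]$. Integration up to $\rho e^s=R$ yields $\mathcal W(0)\le(\rho/R)^\theta(E(d)+R^2\|h\|^2)$. ∎

## 4. Test functions that avoid concentrations

For a space-time field $\psi$, put

$$
[\psi]=\sup_t\big(\|\nabla\psi(t)\|+\|\partial_t\psi(t)\|_{L^{6/5}}\big).
$$

Let $\operatorname{Var}$ denote total variation in time with values in $L^{3/2}(\Omega)$.

**Proposition 4.1.** *Let $\mathcal I$ be a bounded open interval. Let $d_k$ be piecewise constant in $t\in\mathcal I$, with admissible values, and put $h_k=h[d_k]$. Assume that*

$$
\sup_tE(d_k)+\int_{\mathcal I}\|h_k\|^2\,dt+\operatorname{Var}(d_k;\mathcal I)\le C_0
$$

*and that $\nabla d_k\to\nabla d$ in measure. Let $\phi\in C_c^\infty(\Omega\times\mathcal I)$ be divergence-free with $|\phi|\le1$, and let $\varepsilon>0$. Then there are divergence-free $\phi_k\in C_c^\infty(\Omega\times\mathcal I)$ such that*

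$$
|\phi_k|\le4,\qquad[\phi_k-\phi]\le\varepsilon,\qquad\limsup_k\|(\nabla d_k)\phi_k-(\nabla d)\phi\|_{L^2(\Omega\times\mathcal I)}\le\varepsilon .
$$

*Proof.* We modify $\phi$ once for each range of sizes of $|\nabla d_k|$. Each modification uses time intervals so short that the corresponding part of $d_k$ barely moves.

**Step 1. Parameters.** Let $K\times I\subset\Omega\times\mathcal I$ be a compact neighborhood of $\operatorname{supp}\phi$. For a small $\varrho_0>0$, define

$$
\varrho_{j+1}=\varrho_j^{1.05},\qquad J_j=\lfloor0.02\log_2(1/\varrho_j)\rfloor,\qquad\sigma_j=J_j^{-1/4},\qquad\delta_j=\varrho_j^{3/2}.
$$

We write $\omega_j$ for any quantity bounded by $CJ_j^{-c}$, where $C,c>0$ are independent of $j$, $k$ and $\varrho_0$. Since $J_j$ grows geometrically, $\sum_j\omega_j\to0$ as $\varrho_0\to0$.

Fix $k$ and $j$, and drop the index $j$ from the parameters. We use the $J$ radii $r=2^{-l}\varrho$, $1\le l\le J$. They satisfy $\varrho^{1.03}\le\sigma r\le\varrho$.

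Let $\beta_n$ be a smooth partition of unity in time subordinate to the intervals $I_n=((n-1)\delta,(n+1)\delta)$, with $|\beta_n'|\le C/\delta$. Consider only intervals that meet $I$. Call $n$ *good* if

$$
\int_{I_n}\|h_k\|^2\,dt+\operatorname{Var}(d_k;I_n)\le J\delta .
$$

The other intervals have total length at most $C/J$. For good $n$, choose $s_n\in I_n$ with $\|h_k(s_n)\|^2\le J$.

**Step 2. Building blocks.** Fix a good $n$ and a radius $r$. Let $\zeta_a$, $a\in r\mathbb Z^3$, be a standard smooth partition of unity subordinate to the balls $B_r(a)$.

Count the dense balls of radius $\sigma r$ for $d_k(s_n)$ that meet $B_r(a)$. Call $B_r(a)$ *active* if this number is between $1$ and $\sigma^{-3/2}$, and *crowded* if it is larger. By (3.1), there are at most $C/(\sigma r)$ active balls, and the radii of the crowded balls have sum at most $C\sigma^{1/2}$.

Let $B_r(a)$ be active and let $\mathbf e_i$ be a coordinate vector. Choose a smooth function $f_{a,i}:\mathbf e_i^\perp\to[0,1]$ that equals $1$ on the projections of the dense balls just counted, and satisfies

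$$
|\nabla f_{a,i}|\le C/(\sigma r),\qquad\operatorname{area}(\operatorname{supp}f_{a,i})\le C\sigma^{1/2}r^2 .
$$

Let $\xi_{a,i}=\nabla\Delta^{-1}f_{a,i}$ in this plane. The kernel is bounded by $C/|x|$, whose integral over a planar set is at most $C$ times the square root of its area. Hence

$$
|\xi_{a,i}|\le C\sigma^{1/4}r,\qquad|\nabla\xi_{a,i}|\le C\sigma^{-3/4}.
$$

Extend $f_{a,i}$ and $\xi_{a,i}$ independently of $x_i$, and set

$$
Y_{a,i}=\operatorname{curl}(\zeta_a\,\mathbf e_i\times\xi_{a,i})=\zeta_af_{a,i}\,\mathbf e_i+\nabla\zeta_a\times(\mathbf e_i\times\xi_{a,i}).
$$

This field is divergence-free and supported in $B_r(a)$. It satisfies

$$
|Y_{a,i}-\zeta_af_{a,i}\,\mathbf e_i|\le C\sigma^{1/4},\qquad|\nabla Y_{a,i}|\le C/(\sigma r).\tag{4.1}
$$

**Step 3. Iteration.** Put $\phi^0=\phi$ and $\phi^{j+1}=\phi^j-\psi^j$, where

$$
\psi^j=\frac1J\sum_r\psi_r,\qquad\psi_r=\sum_{n\text{ good}}\beta_n(t)\sum_{a\text{ active}}\sum_{i=1}^3\phi^j_i(a,s_n)\,Y^{n,r}_{a,i}(x).
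$$

Step $j$ enlarges the support by at most $\varrho_j+2\delta_j$, so all supports stay in $K\times I$. We show by induction that the components of every $\phi^j$ are bounded by $2$.

Assume this up to index $j$. At each time, $\psi_r$ and $\partial_t\psi_r$ are supported in a set of volume at most $Cr^2/\sigma$. Also $|\nabla\psi_r|\le C/(\sigma r)$ and $|\partial_t\psi_r|\le C/\delta$. For $r'\le r$ it follows that $\int|\nabla\psi_r||\nabla\psi_{r'}|\le C\sigma^{-3}r'/r$. Summing over pairs of dyadic radii gives

$$
\|\nabla\psi^j\|^2\le C\sigma^{-3}/J=CJ^{-1/4}.
$$

In addition, $\|\partial_t\psi^j\|_{L^{6/5}}\le C\delta^{-1}(\varrho^2/\sigma)^{5/6}=C\sigma^{-5/6}\varrho^{1/6}$. Therefore

$$
[\psi^j]\le\omega_j,\qquad|\operatorname{supp}\psi^j|\le\omega_j .\tag{4.2}
$$

For $l<j$ we have $|\nabla\psi^l|\le C\varrho_l^{-1.03}$ and $|\partial_t\psi^l|\le C/\delta_l$. Because $\varrho_{l+1}=\varrho_l^{1.05}$, the oscillation of $\phi^j$ on each $B_r(a)\times I_n$ is at most $\omega_j$. Together with (4.1), this gives

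$$
\phi_i^{j+1}=(1-\chi_i^j)\phi_i^j+O(\omega_j),\qquad\chi_i^j:=\frac1J\sum_r\sum_{n\text{ good}}\beta_n\sum_{a\text{ active}}\zeta_af^{n,r}_{a,i}\in[0,1].\tag{4.3}
$$

Thus $|\phi_i^{j+1}|\le1+\sum_{l\le j}\omega_l\le2$ if $\varrho_0$ is small. This closes the induction.

**Step 4. The cutoffs cover the energy.** Let

$$
F_j=\{(x,t)\in K\times I:\ \varrho_{j+1}^{-1}<|\nabla d_k|\le\varrho_{j+2}^{-1}\}.
$$

We claim that

$$
\iint_{F_j}(1-\chi_i^j)|\nabla d_k|^2\le\omega_j .\tag{4.4}
$$

Since $\chi_i^j$ is an average over $r$, we may fix $r$. Times in intervals that are not good, and times with $\|h_k(t)\|^2>J$, contribute at most $C/J$. By Lemma 3.2 applied to $d_k(t)$, the crowded balls contribute at most $C\sigma^{\theta/2}\int_I(1+\|h_k\|^2)\le\omega_j$.

Now let $n$ be good, let $t\in I_n$, and suppose $\|h_k(t)\|^2\le J$. Put $e=d_k(t)$, $e'=d_k(s_n)$ and $w=e-e'$. Outside the crowded balls, $\sum_a\zeta_af_{a,i}=1$ on $D_{\sigma r}(e')$. It therefore suffices to bound $\int_S|\nabla e|^2$, where

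$$
S=\{x\in K\setminus D_{\sigma r}(e'):\ \varrho^{-1.05}<|\nabla e|\le\varrho^{-1.1025}\}.
$$

Put $\ell=\varrho^{1.11}$ and $D=D_\ell(e)\cup D_\ell(e')$. By (3.1),

$$
\int_{S\cap D}|\nabla e|^2\le C\ell^2\varrho^{-2.205}=C\varrho^{0.015}.
$$

Since $|w|\le2$ and $\|w\|_{L^{3/2}}\le J\delta$, we have $\|w\|\le C(J\delta)^{3/4}\le\varrho^{1.12}$. On each ball $B$ of radius $\ell$ that is dense for neither map, use

$$
\|\nabla w\|_{L^2(B)}^2\le C\|w\|_{L^2(B)}\|\nabla^2w\|_{L^2(B)}+C\ell^{-2}\|w\|_{L^2(B)}^2 .
$$

Summing and applying (3.2) gives

$$
\int_{K\setminus D}|\nabla w|^2\le C\big(\|w\|/\ell+\|w\|^2/\ell^2\big)\le C\varrho^{0.01}.
$$

On $S$ we have $|\nabla e|^2\le4|\nabla w|^2+8\varrho^{2.1}|\nabla e'|^4$, as one sees by distinguishing whether $|\nabla e'|\le\frac12\varrho^{-1.05}$. Finally, (3.2) at radius $\sigma r$ gives $\int_S|\nabla e'|^4\le C\varrho^{-2.06}$. Altogether $\int_S|\nabla e|^2\le C\varrho^{0.01}$, which proves (4.4).

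**Step 5. Conclusion.** Choose $N=N(k)$ so large that the integral of $|\nabla d_k|^2$ over $\{|\nabla d_k|>\varrho_{N+1}^{-1}\}$ is at most $1/k$. Put $\phi_k=\phi^N$. By (4.2), both $[\phi_k-\phi]$ and $|\operatorname{supp}(\phi_k-\phi)|$ are at most $\sum_j\omega_j$.

For $j<N$, (4.3) gives $|(\phi_k)_i|\le2(1-\chi_i^j)+\sum_l\omega_l$. With $R=\varrho_1^{-1}$, estimate (4.4) therefore yields

$$
\iint_{\{|\nabla d_k|>R\}}|\nabla d_k|^2|\phi_k|^2\le C\sum_j\omega_j+C/k .
$$

By convergence in measure,

$$
\limsup_k\big\|\nabla d_k1_{\{|\nabla d_k|\le R\}}-\nabla d\big\|_{L^2_{t,x}}\le2\big\|\nabla d\,1_{\{|\nabla d|\ge R\}}\big\|_{L^2_{t,x}}.
$$

Also $(\nabla d)(\phi_k-\phi)\to0$ in $L^2_{t,x}$ as $\varrho_0\to0$, uniformly in $k$, because $\phi_k-\phi$ is bounded and has small support. Taking $\varrho_0$ small completes the proof. ∎

## 5. Proof of Theorem 1

### 5.1 The approximation

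We use minimizing movements with De Giorgi's variational interpolation [AGS, Chapter 3]. See [BKS] for related schemes with inertia. The scheme keeps $|d|=1$, produces admissible directors, and permits every test function in $\mathsf V$.

Let $P_k$ be the projection onto the first $k$ Stokes eigenfunctions. It is orthogonal in both $\mathsf H$ and $\mathsf V$. Define $\mathcal N_k(u)\in P_k\mathsf H$ by

$$
(\mathcal N_k(u),\phi)=-(P_ku\otimes P_ku,\nabla P_k\phi).
$$

Then $(\mathcal N_k(u),u)=0$, $\|\mathcal N_k(u)\|\le C_k\|u\|^2$, and $\|\mathcal N_k(u)\|_{\mathsf V'}\le C\|u\|^{1/2}\|\nabla u\|^{3/2}$.

Put $u^0=P_ku_0$ and $d^0=d_0$. Choose a time step $\tau\le1/k$ with $\tau\|\nabla u^0\|^2\le1$ and $2\tau C_k^2(\mathcal E_0+1)^2\le k^{-2}$.

Given $(u^{n-1},d^{n-1})$, put $v^n=u^{n-1}-\tau\mathcal N_k(u^{n-1})$. Choose a bounded matrix field $G^n$ with $\|G^n-\nabla d^{n-1}\|\le1/k$. Write $\mathcal B^ny=G^ny-L_{d^{n-1}}\nabla y$ and $Q^n=Q_{d^{n-1}}$. For $0<s\le\tau$, let $\mathfrak m(s)$ be the minimum over $(y,e)\in\mathsf V\times\mathcal A$ of

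$$
E(e)-\frac{(v^n,y)}\tau+\frac1{2s}\Big(\frac{\|y\|^2}\tau+Q^n(y,y)+\gamma\|e-d^{n-1}+\mathcal B^ny\|^2\Big).
$$

A minimizer $(y_s,e_s)$ exists by the direct method. Set

$$
u_s=\frac{y_s}s,\qquad g_s=\gamma\Big(\frac{e_s-d^{n-1}}s+\mathcal B^nu_s\Big),\qquad\mathcal D_s=Q^n(u_s,u_s)+\frac{\|g_s\|^2}\gamma .\tag{5.1}
$$

By Lemma 2.1, $e_s$ is admissible and $h[e_s]=\Pi_{e_s}g_s$. Variation in $y$ gives

$$
\tau^{-1}(u_s-v^n,\phi)+Q^n(u_s,\phi)+(g_s,\mathcal B^n\phi)=0\qquad\text{for all }\phi\in\mathsf V.\tag{5.2}
$$

The function $\mathfrak m$ is nonincreasing. Comparison with $(0,d^{n-1})$ gives $\mathfrak m\le E(d^{n-1})$, and hence $E(e_s)\le E(d^{n-1})+\frac12\|v^n\|^2$. At a point of differentiability, using $(y_s,e_s)$ as a competitor at nearby values of $s$ gives

$$
-2\mathfrak m'(s)=\tau^{-1}\|u_s\|^2+\mathcal D_s .
$$

Since $\int_0^\tau(-\mathfrak m')\le E(d^{n-1})-\mathfrak m(\tau)$, some such point $s$ satisfies $-\tau\mathfrak m'(s)\le E(d^{n-1})-\mathfrak m(\tau)$. Written out, this says

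$$
\tfrac12\|u_s\|^2+E(e_\tau)+\tfrac12\|u_\tau-v^n\|^2+\tfrac\tau2(\mathcal D_s+\mathcal D_\tau)\le\tfrac12\|v^n\|^2+E(d^{n-1}).
$$

With this $s$, define

$$
(u^n,\hat d^n,g^n,\mathcal D^n)=(u_s,e_s,g_s,\mathcal D_s),\qquad(\tilde u^n,d^n,\tilde g^n,\tilde{\mathcal D}^n)=(u_\tau,e_\tau,g_\tau,\mathcal D_\tau).
$$

As long as the energy is at most $\mathcal E_0+1$, our choice of $\tau$ gives

$$
\tfrac12\|v^n\|^2-\tfrac12\|u^{n-1}\|^2=\tfrac12\|v^n-u^{n-1}\|^2\le\tau k^{-2}.
$$

By induction, for $n\tau\le k$,

$$
\tfrac12\|u^n\|^2+E(d^n)+\tfrac12\sum_{l\le n}\Big(\|\tilde u^l-v^l\|^2+\tau\mathcal D^l+\tau\tilde{\mathcal D}^l\Big)\le\mathcal E_0+\frac1k .\tag{5.3}
$$

### 5.2 Compactness

Let $u_k,\tilde u_k,d_k,\hat d_k,g_k,\tilde g_k,G_k$ take the values with index $n$ on $((n-1)\tau,n\tau]$. Let $u_k^-,d_k^-$ take the values $u^{n-1},d^{n-1}$ there. Let $\bar u_k,\bar d_k$ be the piecewise affine interpolants of $u^n,d^n$. All statements below refer to bounded time intervals and a diagonal subsequence.

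By (5.3), the velocities are bounded in $L^2\mathsf V\cap L^\infty\mathsf H$, the directors in $L^\infty H^1$, and $g_k,\tilde g_k$ in $L^2_{t,x}$. Let $g,\tilde g$ be the weak limits of the last two.

We have $\|\mathcal B^ny\|_{L^{3/2}}\le C\|\nabla y\|$. So (5.1) bounds $\partial_t\bar d_k$ in $L^2L^{3/2}$ and gives $\|\hat d^n-d^{n-1}\|_{L^{3/2}}\le C\sqrt\tau$. By Arzelà–Ascoli, $\bar d_k,d_k,d_k^-,\hat d_k$ converge in $L^2(\Omega)$, uniformly in time, to one limit $d\in C_wH^1$. It has values in $\mathcal A$, and $d(0)=d_0$.

By (5.2), $\partial_t\bar u_k$ is bounded in $L^{4/3}\mathsf X'$. Thus $\bar u_k,u_k,u_k^-$ converge uniformly in $\mathsf X'$ to some $u\in C_w\mathsf H$ with $u(0)=u_0$. The bound in $L^2\mathsf V$ upgrades this to convergence in $L^2\mathsf H$. By (5.3), $\tilde u_k$ has the same limit. All these velocities converge weakly in $L^2\mathsf V$.

Apply Lemma 3.1(ii) to $d_k$, $\hat d_k$ and, away from $t=0$, to $d_k^-$. We obtain

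$$
\Pi_dg=\Pi_d\tilde g=h[d]=:h,\qquad\nabla d_k^-\to\nabla d\ \text{ in measure}.\tag{5.4}
$$

In particular, $G_k\to\nabla d$ strongly in $L^2L^{6/5}$.

### 5.3 The equations

Since $\tilde u_k\rightharpoonup u$ in $L^2L^6$, we may pass to the limit in (5.1) with $s=\tau$. This gives $\partial_td+\mathcal B_du=\tilde g/\gamma$. The left side is orthogonal to $d$, so $\tilde g=h$. This proves (1.6).

Let $\psi\in C_c^\infty(\Omega\times(t_0,t_1))$ be divergence-free, with $t_0>0$. By (5.2),

$$
\iint g_k\cdot G_k\psi=\int\Big[(\bar u_k,\partial_t\psi)-(\mathcal N_k(u_k^-),\psi)-Q_{d_k^-}(u_k,\psi)+(g_k,L_{d_k^-}\nabla\psi)\Big]dt .\tag{5.5}
$$

For fixed $\psi$, every term on the right converges to the corresponding term for $(u,d,g)$. Moreover, since $\bar u_k$ is bounded in $L^2L^6$, the right side is at most $C[\psi]$ in absolute value, with $C$ independent of $k$ and $\psi$.

Fix such a test function $\phi$ with $|\phi|\le1$. Apply Proposition 4.1 to $d_k^-$, whose variation is bounded because $\partial_t\bar d_k$ is bounded in $L^2L^{3/2}$. Write

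$$
G_k\phi-(\nabla d)\phi=G_k(\phi-\phi_k)+(G_k-\nabla d_k^-)\phi_k+\big((\nabla d_k^-)\phi_k-(\nabla d)\phi\big),
$$

and pair with $g_k$. The first term contributes at most $C\varepsilon$, by (5.5) with $\psi=\phi-\phi_k$. The second contributes at most $C/k$. The third contributes at most $C\varepsilon+o(1)$. Since $\varepsilon$ is arbitrary,

$$
\iint g_k\cdot G_k\phi\longrightarrow\iint g\cdot(\nabla d)\phi .
$$

Finally, $\mathcal B_d\phi\perp d$, so (5.4) gives $g\cdot\mathcal B_d\phi=h\cdot\mathcal B_d\phi$. This proves (1.5) for smooth test functions, and by density for $\phi\in\mathsf X$.

### 5.4 The remaining assertions

Inequality (1.7) follows from (5.3) by weak lower semicontinuity, since $|g|\ge|h|$ and $\tilde g=h$.

By Fatou's lemma, for a.e. $t$ some subsequence of $\|h[d_k(t)]\|$ is bounded. Lemma 3.1(i) then gives (a).

If (1.7) is an equality at time $t$, then (5.3) and the lower semicontinuity of each term force $E(d_k(t))\to E(d(t))$. Since $W$ is a positive definite quadratic form in the gradient, $d_k(t)\to d(t)$ in $H^1$. Under the hypothesis of (b), dominated convergence gives $\nabla d_k\to\nabla d$ in $L^2(\Omega\times(0,t_1))$. Identity (1.3) for $d_k$ then passes to the limit. ∎

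## 6. Proof of Theorem 2

We use a relative energy, as in [La2]. Let $(\tilde u,\tilde d)$ now denote the smooth solution, with molecular field $\tilde h$. Put $U=u-\tilde u$ and $w=d-\tilde d\in H^1_0$.

Write $f=\operatorname{div}W_P-W_z$, evaluated at $\tilde d$. Then $f=\tilde h+\kappa\tilde d$ for a smooth scalar $\kappa$. Since $\tilde d\cdot w=-|w|^2/2$, expansion of $W$ gives

$$
E(d)-E(\tilde d)+(\tilde h,w)\ge c\|\nabla w\|^2-C\|w\|^2 .
$$

Hence, for a large constant $\Lambda$,

$$
\mathcal F:=\tfrac12\|U\|^2+E(d)-E(\tilde d)+(\tilde h,w)+\Lambda\|w\|^2\ge c\big(\|U\|^2+\|w\|_{H^1}^2\big).
$$

Take $\varphi=\partial_t\tilde d$ in (1.4). Then $\Pi_d\varphi=\varphi-(w\cdot\varphi)(\tilde d+w)$. The integrand is a polynomial of degree at most two in $\nabla w$, with coefficients smooth in the bounded variable $w$. Taylor's formula and the symmetry of the second variation of $E$ give

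$$
(h-\tilde h,\partial_t\tilde d)=(\partial_tf-\kappa\,\partial_t\tilde d,w)+O(\|w\|_{H^1}^2)=(\partial_t\tilde h,w)+O(\|w\|_{H^1}^2).\tag{6.1}
$$

On a Lipschitz domain, $\mathsf X$ contains all divergence-free $W_0^{1,4}$ fields [Ga, §III.4]. So we may test (1.5) with $\tilde u$. We also test the smooth momentum equation with $U$. Combine these identities with (1.6), (1.7), (6.1) and $\frac d{dt}E(\tilde d)=-(\tilde h,\partial_t\tilde d)$. Writing $\delta\mathcal B=\mathcal B_d-\mathcal B_{\tilde d}$, we obtain

$$
\begin{aligned}
\mathcal F(t)+\int_0^t\Big(Q_d(U,U)+\frac{\|h-\tilde h\|^2}\gamma\Big)\le\int_0^t\Big[&(Q_{\tilde d}-Q_d)(\tilde u,U)-(U\otimes U,\nabla\tilde u)+(h-\tilde h,\delta\mathcal B\,\tilde u)\\
&-(\tilde h,\delta\mathcal B\,U)+2\Lambda(w,\partial_tw)+C\mathcal F\Big].
\end{aligned}
$$

Here $|\delta\mathcal B\,v|\le|\nabla w||v|+C|w||\nabla v|$. Moreover,

$$
\partial_tw=\gamma^{-1}(h-\tilde h)-(\nabla w)u-(\nabla\tilde d)U+L_d\nabla U+(L_d-L_{\tilde d})\nabla\tilde u,
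$$

and $(w,(\nabla w)u)=0$. The integrand on the right is therefore at most

$$
C\mathcal F+C\mathcal F^{1/2}\big(\|\nabla U\|+\|h-\tilde h\|\big).
$$

Young's inequality and Gronwall's lemma give $\mathcal F=0$. ∎

## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, Birkhäuser, 2005.

[Be] F. Bethuel, On the singular set of stationary harmonic maps, *Manuscripta Math.* 78 (1993).

[BKS] B. Benešová, M. Kampschulte, S. Schwarzacher, A variational approach to hyperbolic evolutions and fluid-structure interactions, *J. Eur. Math. Soc.* 26 (2024).

[BN] F. Brandt, V. Nguyen, Existence of global weak solutions for a simplified Ericksen–Leslie fluid interacting with a rigid body, arXiv:2611.20677.

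[DLL] W. Ding, J. Li, W. Li, Nonstationary weak limit of a stationary harmonic map sequence, *Comm. Pure Appl. Math.* 56 (2003).

[EG] L. C. Evans, R. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC, 1992.

[EL] E. Emmrich, R. Lasarzik, Existence of weak solutions to the Ericksen–Leslie model for a general class of free energies, arXiv:1711.10277.

[Ev] L. C. Evans, Partial regularity for stationary harmonic maps into spheres, *Arch. Ration. Mech. Anal.* 116 (1991).

[Fa] K. Falconer, *The Geometry of Fractal Sets*, Cambridge, 1985.

[Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[HKL1] R. Hardt, D. Kinderlehrer, F.-H. Lin, Existence and partial regularity of static liquid crystal configurations, *Comm. Math. Phys.* 105 (1986).

[HKL2] R. Hardt, D. Kinderlehrer, F.-H. Lin, Stable defects of minimizers of constrained variational principles, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 5 (1988).

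[JL] N. Jiang, Y.-L. Luo, On well-posedness of Ericksen–Leslie's hyperbolic incompressible liquid crystal model, *SIAM J. Math. Anal.* 51 (2019).

[Ko] J. Kortum, Concentration-cancellation in the Ericksen–Leslie model, arXiv:1912.10429.

[KW] J. Kortum, C. Wang, Existence and compactness of global weak solutions of three-dimensional axisymmetric Ericksen–Leslie system, arXiv:2403.18559.

[La1] R. Lasarzik, Measure-valued solutions to the Ericksen–Leslie model equipped with the Oseen–Frank energy, arXiv:1711.04638.

[La2] R. Lasarzik, Weak-strong uniqueness for measure-valued solutions to the Ericksen–Leslie model equipped with the Oseen–Frank free energy, arXiv:1711.03371.

[La3] R. Lasarzik, Dissipative solution to the Ericksen–Leslie system equipped with the Oseen–Frank energy, arXiv:2001.02131.

[La4] R. Lasarzik, Energy-variational structure in evolution equations, arXiv:2503.11438.

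[Li] F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, *Ann. of Math.* 149 (1999).

[LLW] F.-H. Lin, J. Lin, C. Wang, Liquid crystal flows in two dimensions, *Arch. Ration. Mech. Anal.* 197 (2010).

[LW1] F.-H. Lin, C. Wang, Global existence of weak solutions of the nematic liquid crystal flow in dimension three, *Comm. Pure Appl. Math.* 69 (2016); arXiv:1408.4146.

[LW2] F.-H. Lin, C. Wang, Recent developments of analysis for hydrodynamic flow of nematic liquid crystals, arXiv:1408.4138.

[Na] S. Nadler, *Continuum Theory*, Dekker, 1992.

[SS] E. Sandier, S. Serfaty, *Vortices in the Magnetic Ginzburg–Landau Model*, Birkhäuser, 2007.

[WW] M. Wang, W. Wang, Global existence of weak solution for the 2-D Ericksen–Leslie system, arXiv:1305.0622.
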